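\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\own}{\operatorname{own}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1}: \emph{#2.}\smallskip}

\title{A universal Dirac theorem for random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Lee and Sudakov proved that if $p\ge C\log n/n$, then a.a.s.\ every spanning subgraph of $G(n,p)$ with minimum degree at least $(1/2+\eps)np$ has a Hamilton cycle. We show that, for a suitable constant $C$, every such subgraph contains all $n$-vertex graphs of bounded degree which can be built by adding pendant vertices and ears of length at least $C\log n/\log(np)$. In particular, it contains every $2$-factor, and every spanning planar graph of bounded degree, whose girth is at least a large constant times $\log n/\log(np)$. The constant $1/2$ cannot be lowered, and the bounds on $p$ and on the girth are optimal up to constant factors.
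\end{abstract}

\section{Introduction}

A graph is \emph{Hamiltonian} if it has a cycle through all of its vertices. Dirac \cite{Dirac} showed that minimum degree $n/2$ forces a graph on $n\ge3$ vertices to be Hamiltonian. A slightly larger minimum degree forces many other spanning subgraphs. For instance, by a theorem of Koml\'os, S\'ark\"ozy and Szemer\'edi \cite{KSS}, minimum degree $(1/2+\eps)n$ forces all spanning trees of bounded degree.

We are concerned with results of this kind inside the binomial random graph $G(n,p)$. An event holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $n$ grows. Sudakov and Vu \cite{SuVu} began the systematic study of \emph{local resilience}, which asks how many edges must be deleted at each vertex to destroy a given property. Answering one of their questions, Lee and Sudakov \cite{LeSu} proved that for $p\ge C(\eps)\log n/n$, a.a.s.\ every spanning subgraph of $G(n,p)$ with minimum degree at least $(1/2+\eps)np$ is Hamiltonian. Hitting time versions were obtained by Montgomery \cite{MoBorn} and by Nenadov, Steger and Truji\'c \cite{NST}. Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov \cite{DKLMPS} extended the theorem to sparse pseudorandom graphs.

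It is natural to ask what else these subgraphs must contain. Balogh, Csaba and Samotij \cite{BCS} found in them all almost spanning trees of bounded degree. Wide classes of spanning subgraphs are covered by the results of Allen, B\"ottcher, Ehrenm\"uller and Taraz \cite{ABET} and of Allen, B\"ottcher, Kohayakawa and Neve \cite{ABKN}, but these need $np$ to be at least a power of $n$. For $p=C\log n/n$ the question is difficult even when no edges are deleted. In that setting Montgomery \cite{MoTrees} proved that $G(n,p)$ contains all spanning trees of bounded degree. Recently Cohen Antonir, Lichev and Zhukovskii \cite{CLZ} showed that it contains all $2$-factors of girth at least $C\log n/\log\log n$, and they found the right order of the girth whenever $C\log n/n\le p=n^{-1+o(1)}$.

Our theorem treats a class which includes Hamilton cycles, trees and $2$-factors of large girth. The following is a minor variant of a standard notion (see, e.g., \cite{LiOs}).

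\begin{defn}
Let $L\ge2$ be an integer. A graph is \emph{$L$-path-degenerate} if it can be built from the empty graph by steps of two kinds: adding a new vertex joined to at most one old vertex, or adding an \emph{ear}, that is, a path on $L$ new vertices each of whose two ends is joined to one old vertex.
\end{defn}

Longer ears can be obtained by combining the two kinds of steps.

\begin{thm}\label{thm:main}
For all positive $\eps$ and $\Delta$ there exists a constant $C$ such that for
\[ p\ge \frac{C\log n}{n}\qquad\text{and}\qquad L=\left\lceil\frac{C\log n}{\log (np)}\right\rceil, \]
a.a.s.\ every spanning subgraph of $G(n,p)$ with minimum degree at least $(1/2+\eps)np$ contains every $L$-path-degenerate graph with $n$ vertices and maximum degree at most $\Delta$.
\end{thm}

\begin{cor}\label{cor:main}
With $p$ and $L$ as above, a.a.s.\ every such subgraph contains each of the following graphs with $n$ vertices and maximum degree at most $\Delta$:
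\begin{enumerate}[(i)]
\setlength{\itemsep}{0pt}
\item every $2$-factor of girth greater than $L$, and in particular a Hamilton cycle;
\item every graph obtained from a multigraph by subdividing each edge at least $L$ times;
\item every planar graph with no cycle of length at most $5L$, and in particular every tree.
\end{enumerate}
\end{cor}

Only (iii) needs a comment. Consider a connected plane graph of minimum degree at least $2$ and girth greater than $5L$ which is not a cycle. After the vertices of degree $2$ are suppressed, Euler's formula gives a face bounded by at most five edges. One of these comes from a path with at least $L$ inner vertices, which supplies an ear that can be removed.

The constant $1/2$ and the order of magnitude of $p$ are best possible already for a Hamilton cycle \cite{LeSu}. The order of magnitude of $L$ is best possible as well. Indeed, let $2\le L\le\log n/(5\log(np))$. The expected number of cycles of length at most $2L+1$ in $G(n,p)$ is at most $(np)^{2L+1}\le n^{3/5}$, so a.a.s.\ there is no $2$-factor with all cycle lengths between $L+1$ and $2L+1$.

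The main point of the proof is the construction of a \emph{linking system}, a set of vertices which can be partitioned into short paths joining given terminals according to any desired permutation. Hyde, Morrison, M\"uyesser and Pavez-Sign\'e \cite{HMMP} built such systems from sorting networks, and their optimal depth in $G(n,p)$ was determined in \cite{CLZ}. We need depth $O(\log n/\log(np))$ in a subgraph chosen by an adversary. The pigeonhole principle gives vertex sets which realize many permutations, and the character theory of the symmetric group shows that a bounded number of these sets, suitably joined, realize all of them.

\bigskip

\noindent\textbf{Notation}. We write $e(A,B)$ for the number of pairs $(u,v)\in A\times B$ which form an edge. The length of a path is its number of edges. A path in a rooted tree is \emph{vertical} if it goes from a vertex, its top, to a descendant of that vertex. Every vertex counts as its own descendant. Permutations are multiplied from left to right. Logarithms are natural, and $n$ is always large in terms of all constants. Throughout,
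\[ d=np,\qquad \ell=\frac{\log n}{\log d},\qquad N_0=\frac{n}{\sqrt C\,\ell}. \]
Note that $\ell\ge1$, that $e^{O(\ell)}=n^{o(1)}$, and that $pN_0\ge\sqrt C\log d$.

\section{Properties of random graphs}

We use the symmetric Lov\'asz Local Lemma and the following form of Chernoff's inequality (see, e.g., \cite{AlSp,JLR}).

\begin{thm}\label{thm:chernoff}
Let $X$ be a sum of independent random variables with values in $[0,1]$. If $M\ge\EE X$ and $M,x>0$, then
\[ \PP(X\ge M+x)\le(1+x/M)^{-x/2}\qquad\text{and}\qquad \PP\big(X\le(1-x)\EE X\big)\le e^{-x^2\EE X/2}. \]
\end{thm}

We also need the sparse regularity lemma of Kohayakawa and R\"odl (see \cite{Koh}). A pair $(A,B)$ of disjoint sets is \emph{$(\eta,p)$-regular} if its density differs by at most $\eta p$ from that of $(A',B')$ whenever $A'\subseteq A$, $B'\subseteq B$, $|A'|\ge\eta|A|$ and $|B'|\ge\eta|B|$.

\begin{thm}\label{thm:regularity}
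For every $\eta>0$ there exist $\eta'>0$ and $k_1$ with the following property. Suppose that a graph on $N\ge k_1$ vertices satisfies $e(A,B)\le2p|A||B|$ for all disjoint sets $A,B$ of size at least $\eta'N$. Then all but at most $\eta N$ of its vertices can be partitioned into $k$ clusters of equal size, where $1/\eta\le k\le k_1$, so that all but at most $\eta k^2$ pairs of clusters are $(\eta,p)$-regular.
\end{thm}

The next proposition contains all that we use about the random graph. Put
\[ \zeta_N=20\sqrt{\frac{\log d}{pN}}. \]
For $N\ge N_0$ we have $\zeta_N\le20C^{-1/4}$, which is as small as we wish.

\begin{prop}\label{prop:edges}
If $C$ is large and $p\ge C\log n/n$, then a.a.s.\ $G(n,p)$ has maximum degree at most $2d$, and for every integer $N$ with $N_0\le N\le n$ and all sets $A,B$ of size at most $N$,
\begin{equation}\label{eq:edges}
e(A,B)\le p|A||B|+\zeta_N\,pN\,(|A|+|B|).
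\end{equation}
\end{prop}

\begin{proof}
The degree bound follows from Theorem \ref{thm:chernoff}. Fix $N$, and put $D=pN$ and $\beta=\zeta_ND$, so that $16\le\beta\le 2D$. Fix nonempty sets $A,B$ with $|A\cup B|=s\le2N$, and put $y=ps\le2D$. By Theorem \ref{thm:chernoff} applied to $e(A,B)/2$, the probability that $e(A,B)>p|A||B|+\beta s$ is at most $(1+\beta/y)^{-\beta s/4}$. Moreover,
\[ (1+\beta/y)^{\beta/4}\ge(\beta/y)^2\Big(1+\frac{\beta}{2D}\Big)^{\beta/8}\ge(\beta/y)^2e^{\beta^2/(32D)}\ge(\beta/y)^2d^{12}. \]
There are at most $(4en/s)^s=(4ed/y)^s$ such pairs $A,B$. Hence \eqref{eq:edges} fails for this $N$ with probability at most
\[ \sum_{s=1}^n\Big(\frac{4e\,ps}{\beta^2d^{11}}\Big)^s\le\sum_{s=1}^n\Big(\frac{s}{nd^{10}}\Big)^s=o(1/n). \]
A union bound over $N$ finishes the proof.
\end{proof}

It suffices to prove Theorem \ref{thm:main} with $4\eps$ in place of $\eps$, for $\eps\le1/100$ and $\Delta\ge3$. From now on we fix a graph with the properties in Proposition \ref{prop:edges}, and a spanning subgraph $H$ of it with vertex set $V$ and minimum degree at least $(1/2+4\eps)d$. Neighbors and edge counts of vertices of $V$ refer to $H$, which also satisfies \eqref{eq:edges}.

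\begin{prop}\label{prop:expansion}
Let $N_0\le N\le n$ be an integer.
\begin{enumerate}[(i)]
\setlength{\itemsep}{0pt}
\item If $4\zeta_N\le c\le1$ and every vertex of $A$ has at least $cpN$ neighbors in $B$, then $|B|\ge\min\{cN/2,\ c|A|/(4\zeta_N)\}$.
\item If $A,B$ are disjoint sets of size $N$, and every vertex of either set has at least $(1/2+\eps)pN$ neighbors in the other, then there is a perfect matching between $A$ and $B$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Suppose that $|B|<cN/2$. If $|A|\le N$, then \eqref{eq:edges} gives $c|A|/2\le\zeta_N(|A|+|B|)$, and so $|B|\ge c|A|/(4\zeta_N)$. If $|A|>N$, the same bound for a subset of size $N$ gives $|B|\ge N$, a contradiction.

(ii) If not, then by Hall's theorem there are nonempty sets $I\subseteq A$ and $J\subseteq B$ with $|I|+|J|=N+1$ and $e(I,J)=0$. By symmetry we may assume that $|B\setminus J|\le N/2$. Then $(1/2+\eps)pN|I|\le e(I,B\setminus J)\le(1/2+2\zeta_N)pN|I|$, which is false for large $C$.
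\end{proof}

Call a set $W\subseteq V$ \emph{rich} if $|W|\ge N_0$ and every vertex of $V$ has at least $(1/2+2\eps)p|W|$ neighbors in $W$.

\begin{prop}\label{prop:partition}
If $n_1,\dots,n_k\ge N_0$ are integers with sum $n$, then $V$ can be partitioned into rich sets of sizes $n_1,\dots,n_k$.
\end{prop}

\begin{proof}
Split $V$ into groups of size between $d/2$ and $2d$. Independently give each vertex color $i$ with probability $(1-\eps)n_i/n$, and no color with probability $\eps$. For each color $i$, consider the following bad events: a given vertex has fewer than $(1/2+2\eps)pn_i$ neighbors of color $i$; more than an $n_i/n$ fraction of a given group has color $i$. By Theorem \ref{thm:chernoff} each has probability $e^{-\Omega_\eps(pN_0)}\le d^{-10}$. Since $k\le d$ and all degrees are at most $2d$, each shares variables with $O(d^3)$ others. By the Local Lemma some coloring avoids them all. Color $i$ is then used at most $n_i$ times, and we fill up the color classes with the uncolored vertices.
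\end{proof}

\section{Extension and linking}

This section provides three tools. The first embeds forests so as to fill a given set almost entirely. The second finds paths with prescribed ends. The third is the linking system.

\subsection{Extension}

We use the tree embedding method of Friedman and Pippenger \cite{FrPi} and Haxell \cite{Hax}, as developed by Glebov, Johannsen and Krivelevich (see \cite{MoTrees}). We include a proof of the version that we need.

Suppose that we are given a finite set of \emph{sources}, and for each source $v$ a \emph{list} $\Gamma(v)\subseteq V$. Write $\Gamma(A)=\bigcup_{v\in A}\Gamma(v)$. Let $b,q$ be positive integers and $M>0$, and assume that
\begin{equation}\label{eq:lists}
|\Gamma(A)|\ge b|A|\ \text{ if }|A|\le q,\qquad\qquad |\Gamma(A)|>M+2bq\ \text{ if }|A|>q.
\end{equation}
A \emph{state} is a set $S\subseteq V$ in which each element is either unowned, or owned by one source whose list contains it. Let $\own(A)$ be the number of elements owned by members of $A$. The state is \emph{good} if
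\[ \sigma(A):=|\Gamma(A)\setminus S|+\own(A)-b|A|\ge0 \]
for every set $A$ of at most $q$ sources. The empty state is good. We call $M$ the \emph{capacity}.

\begin{lem}\label{lem:extension}
Assume \eqref{eq:lists}, and let $S$ be a good state.
\begin{enumerate}[(i)]
\setlength{\itemsep}{0pt}
\item Deleting any elements from $S$ leaves a good state.
\item If $|S|\le M$ and a source $v$ owns fewer than $b$ elements, then some element of $\Gamma(v)\setminus S$ can be added to $S$, with owner $v$, so that the state remains good.
\item If $|S|\le M$, then all but at most $bq$ of the vertices outside $S$ have the property that adding that vertex without an owner leaves the state good.
\end{enumerate}
\end{lem}

\begin{proof}
If deleting an element lowers $\own(A)$, then it raises $|\Gamma(A)\setminus S|$. This proves (i).

Now let $|S|\le M$. By \eqref{eq:lists}, $\sigma(A)>0$ whenever $q<|A|\le2q$. Call $A$ \emph{tight} if $|A|\le q$ and $\sigma(A)=0$. The function $\sigma$ is submodular, so for tight sets $A,A'$ we have $\sigma(A\cup A')\le-\sigma(A\cap A')\le0$. It follows that $A\cup A'$ is tight.

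For (ii), let $A$ be the union of all tight sets not containing $v$. Since $\sigma(A\cup\{v\})\ge0=\sigma(A)$ and $v$ owns fewer than $b$ elements, some $u\in\Gamma(v)$ lies outside $S\cup\Gamma(A)$. Adding $u$ with owner $v$ lowers $\sigma$ by at most one on every set, and does not lower it on any tight set. For (iii), let $A$ be the union of all tight sets. Then $|\Gamma(A)\setminus S|\le bq$, and any vertex outside $S\cup\Gamma(A)$ can be added.
\end{proof}

We will verify \eqref{eq:lists} as follows. Let $N_0\le N\le n$ and $c\le1$. Suppose that each source is attached to a vertex, with at most $k$ sources per vertex, and that its list consists of at least $cpN$ neighbors of that vertex. If $b\le c/(20k\zeta_N)$ and $b\le cN/10$, then Proposition \ref{prop:expansion}(i) gives
\begin{equation}\label{eq:standard}
|\Gamma(A)|\ge\min\{cN/2,\,5b|A|\},\quad\text{so \eqref{eq:lists} holds with } q=\Big\lfloor\frac{cN}{10b}\Big\rfloor\text{ and }M=\frac{cN}{4}.
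\end{equation}

The next lemma is an online version of the argument of Balogh, Csaba and Samotij \cite{BCS}. It concerns the following game, played with disjoint sets $X,W\subseteq V$ and a rooted forest $J$ which is known in advance. The vertices of $J$ are presented one at a time, parents before children. An opponent may \emph{take} the presented vertex and give it an image outside $X\cup W$; a taken vertex without children need not get an image. Otherwise we must map the vertex to an unused vertex of $X\cup W$ adjacent to its \emph{anchor}. The anchor of a non-root is the image of its parent, and the anchor of a root is a vertex of $V$ named by the opponent. No vertex serves as an anchor more than $2\Delta$ times.

\begin{lem}\label{lem:fill}
For every $\xi>0$ there exists $\theta=\theta(\xi,\eps,\Delta)>0$ such that the following holds for sufficiently large $C$. Let $N=|X|$. Suppose that $W$ is rich with $\xi N\le|W|\le N$, and that some rich set $X^+$ satisfies $|X^+|\le N$ and $|X\setminus X^+|\le\eps N/2$. Let $J$ have maximum degree at most $\Delta$, at most $(1+\theta)N$ vertices and at most $\theta N$ roots. If the opponent takes at most $\theta N$ vertices, then we can map all the others, using at most $\eps|W|/4$ vertices of $W$.
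\end{lem}

\begin{proof}
Choose $\eta$ small in terms of $\xi,\eps,\Delta$, and let $\eta',k_1$ be given by Theorem \ref{thm:regularity}. Then choose $\theta$ small, and finally $C$ so large that $\zeta=\zeta_N$ is small in terms of all these constants.

\step{1}{Regular pairs}

By \eqref{eq:edges} we can apply Theorem \ref{thm:regularity} to $H[X]$. We obtain $k$ clusters of some size $\nu$. Since $|X^+|\ge(1-\eps/2)N$ and $|X^+\setminus X|\le\eps N/2$, every cluster $A$ satisfies
\[ e(A,X)\ge e(A,X^+)-e(A,X^+\setminus X)\ge(1/2+\eps)p\nu N. \]
Join two clusters if they form a regular pair of density at least $\eps p/2$. All but at most $2\sqrt\eta k$ clusters lie in at most $\sqrt\eta k$ irregular pairs. By the last inequality and \eqref{eq:edges}, each of these is joined to at least $k/2$ clusters. A maximum matching misses at most one cluster of degree at least $k/2$, since two of them would be the ends of an augmenting path of length at most three. So the matched clusters cover at least $(1-4\sqrt\eta)N$ vertices.

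In each matched cluster, call $\lceil2\eta\nu\rceil$ of the vertices the \emph{entry} and the others the \emph{core}. In each matched pair, repeatedly delete any vertex with fewer than $\eps p\nu/4$ neighbors in the current core of the opposite cluster. If this ever removed $\eta\nu$ vertices from one cluster, then at the first such moment these vertices and the opposite core would contradict regularity. So each matched cluster retains an entry $E$ with $|E|\ge\eta\nu$ and a core $K$ with $|K|\ge(1-4\eta)\nu$. We write $E',K'$ for the entry and core of the opposite cluster.

Let $Z_E$ be the set of vertices of $W$ with at least $\eps p|E|$ neighbors in $E$. As $W$ is rich, $e(E,Z_E)\ge(1/2+\eps)p|E||W|$, and so $|Z_E|\ge|W|/2$ by \eqref{eq:edges}. Call a vertex of $V$ \emph{exceptional} if it has fewer than $\eps p|W|$ neighbors in some $Z_E$. It then has more than $(1/2+\eps)p|W|$ neighbors in $W\setminus Z_E$. By \eqref{eq:edges}, the number of exceptional vertices is at most $2k\zeta N/(\eps\xi)\le\theta N/(2\Delta)$.

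\step{2}{Lists}

We keep a separate good state, with $b=2\Delta$, in each core, in each entry, and in $W$.

For a core $K$, the sources are the vertices of $K'\cup E'$, and the lists are their neighborhoods in $K$. Here \eqref{eq:lists} holds with $q=\lceil\eta\nu\rceil$ and capacity $M_0=(1-20\Delta\eta)\nu$. Indeed, the inequality in \eqref{eq:standard} gives $|\Gamma(A)|\ge\min\{\eps\nu/8,5b|A|\}$, and regularity gives $|\Gamma(A)|\ge(1-5\eta)\nu$ when $|A|>q$.

For an entry $E$, the sources are the vertices of $Z_E$, and the lists are their neighborhoods in $E$. By \eqref{eq:standard} the capacity is $\eps|E|/4$.

For $W$, every vertex of $V$ has a source whose list is its neighborhood in $W$. A non-exceptional vertex also has, for each entry $E$, a source whose list is its neighborhood in $Z_E$. By \eqref{eq:standard} the capacity is $\eps|W|/4$.

\step{3}{The strategy}

Repeatedly cut off from $J$ a lowest vertex with at least $\sqrt N/(2\Delta)$ remaining descendants, together with these descendants. This splits $J$ into at most $2\theta N$ subtrees, called pieces, each with at most $\sqrt N$ vertices. Go through the matched pairs in turn and assign pieces to them, sending the two color classes of a piece to opposite clusters. We can keep the two loads within $\sqrt N$ of each other, and we move to the next pair when a load exceeds $M_0-\sqrt N$. No load exceeds $M_0$, and at most $(\theta+5\sqrt\eta)N$ vertices remain unassigned.

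Suppose that we must map a vertex $y$ with anchor $v$. If $y$ is unassigned, map it into $W$. If $y$ is assigned to a cluster with core $K$ and entry $E$, use the first rule that applies:
\begin{enumerate}[(1)]
\setlength{\itemsep}{0pt}
\item if $v\in K'\cup E'$, map $y$ into $K$;
\item if $v\in Z_E$, map $y$ into $E$;
\item if $v$ is not exceptional, map $y$ into $Z_{E'}$;
\item otherwise, map $y$ into $W$.
\end{enumerate}
Each time, the image is supplied by Lemma \ref{lem:extension}(ii), applied to the corresponding source at $v$. It remains to check that no capacity is exceeded. For the cores this holds by the choice of the loads.

Call a vertex of $J$ a \emph{seed} if it is the root of a piece, is taken by the opponent, or is mapped by rule (4). There are at most $4\theta N$ seeds. Within a piece, if a parent is mapped by rule (1) or (2), then its untaken children use rule (1). If it is mapped by rule (3), then they use rule (2). Thus rules (2) and (3) are used only for seeds and their children and grandchildren, so at most $12\Delta^2\theta N$ times. This is less than the capacity of any entry. Finally, the number of vertices mapped into $W$ is at most $(14\Delta^2\theta+5\sqrt\eta)N\le\eps|W|/4$.
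\end{proof}

\subsection{Connection}

In this subsection and the next, $W$ is a rich set of size $\Omega(n)$. The sources are the vertices of $V$, and the lists are their neighborhoods in $W$. We use \eqref{eq:standard} with $N=|W|$, $c=\eps$ and $b=\lfloor d^{2/5}\rfloor$. Thus the capacity is $\eps|W|/4$, and $bq\le\eps|W|/10$. Put
\[ a=\lfloor d^{1/3}\rfloor,\qquad k_*=\lceil4\ell\rceil+10,\qquad g=2k_*+4. \]
Then $a^{k_*}\ge n$ and $g\le40\ell$.

A good state $S$ is \emph{light} if $|S|\le\eps|W|/10$, no vertex owns more than $a$ elements, and the vertices of $W\setminus S$ own nothing. A path in $H$ is \emph{addable} if its ends lie outside $W\setminus S$, its inner vertices lie in $W\setminus S$, and the inner vertices can be added to $S$ so that the state stays good, each of them being unowned or owned by a neighbor on the path. In our applications every vertex lies on a bounded number of added paths. So to check lightness we only need to bound $|S|$.

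\begin{lem}\label{lem:connect}
Let $S$ be light and $k\ge1$. Let $A,B$ be disjoint sets outside $W\setminus S$, each of size at least $n/a^k$. Then there is an addable path from $A$ to $B$ of any given length between $2k+2$ and $2g$. In particular, any two distinct vertices outside $W\setminus S$ are joined by addable paths of length $g$ and of length $2g$.
\end{lem}

\begin{proof}
Write the length as $k'+k''+2$ with $k',k''\ge k$. By Lemma \ref{lem:extension}(ii), we can grow a forest of depth $k'$ with roots in $A$, in which generation $i$ has $\lceil\eps|W|a^{i-k'}/100\rceil$ vertices, and each vertex owns its at most $a$ children. Then grow such a forest of depth $k''$ from $B$. Together they add at most $\eps|W|/20$ vertices to the state.

Since $W$ is rich, \eqref{eq:edges} shows that each of the two last generations has at least $(1/2+\eps)|W|$ neighbors in $W$. So at least $2\eps|W|$ vertices of $W$ have a neighbor in both. By Lemma \ref{lem:extension}(iii), one of these lies outside the current state and can be added without an owner. It completes a path of the required length. Delete all other new vertices, using Lemma \ref{lem:extension}(i).
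\end{proof}

We will also need to cover a prescribed set by parents of leaves. This idea is due to Glebov, Johannsen and Krivelevich, and the use of longer and longer paths follows Montgomery \cite{MoTrees}.

Let $P\subseteq V\setminus W$. Suppose that distinct vertices of $V\setminus(W\cup P)$ arrive as \emph{requests}, in consecutive batches numbered $k=10,\dots,k_*$. When a request $v$ of batch $k$ arrives, we look for an addable path of length $2k+2$ from $v$ to a vertex of $P$ not yet reached in this way. If there is one, we add it, and otherwise the request \emph{fails}. Other vertices may be added to the state between requests.

\begin{lem}\label{lem:cover}
Suppose that the state stays light, that batch $10$ has at least $|P|+n/a^{10}$ requests, and that each batch $k>10$ has at least $2n/a^{k-1}$ requests. Then every vertex of $P$ is reached.
\end{lem}

\begin{proof}
We show by induction that after batch $k$ fewer than $n/a^k$ vertices of $P$ are unreached. For $k=k_*$ this is the assertion. The number of successes in batch $k$ is at most the number of vertices unreached before it. Hence at least $n/a^k$ of its requests fail. If at least $n/a^k$ vertices remain unreached, then Lemma \ref{lem:connect} gives an addable path of length $2k+2$ from a failed request $v$ to one of them. By Lemma \ref{lem:extension}(i), this path was already addable when $v$ arrived, a contradiction.
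\end{proof}

\subsection{Linking}

We need two facts about the irreducible characters of the symmetric group $\Sym(w)$. The first is a special case of a theorem of Larsen and Shalev \cite{LaSh}. Their bound for a permutation with at most $f\ge1$ fixed points is $\chi(1)^{1-\log(w/f)/(2\log w)+o(1)}$, uniformly as $w\to\infty$. For the second, see Liebeck and Shalev \cite{LiSh}.

\begin{thm}\label{thm:characters}
(i) If $w$ is sufficiently large and $\pi\in\Sym(w)$ has at most $w^{3/4}$ fixed points, then $|\chi(\pi)|\le\chi(1)^{9/10}$ for every irreducible character $\chi$.

(ii) The sum of $1/\chi(1)$ over the irreducible characters of $\Sym(w)$ with $\chi(1)>1$ tends to $0$ as $w\to\infty$.
\end{thm}

The next lemma is a relative of the Liebeck--Nikolov--Shalev conjecture on products of conjugates of a set, which was proved by Gill, Lifshitz, Pyber and Szab\'o \cite{GLPS} and Lifshitz \cite{Lif}. The idea of combining random conjugation with character bounds is used in \cite{Lif}. We need a version for distinct sets, and give a direct proof. Let $r=180$.

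\begin{lem}\label{lem:group}
Let $m$ be sufficiently large, and let $\Omega_1,\dots,\Omega_r\subseteq\Sym(m)$ each have size at least $m^{(1-1/2000)m}$. Then there are $\sigma_0,\dots,\sigma_r\in\Sym(m)$ such that
\[ \sigma_0\Omega_1\sigma_1\Omega_2\cdots\Omega_r\sigma_r\supseteq\Alt(m). \]
\end{lem}

\begin{proof}
We are free to multiply each $\Omega_i$ on both sides by permutations, and to pass to subsets.

\step{1}{Passing to well spread subsets}

Fix $i$, and let $\phi(k)$ be the largest number of members of $\Omega_i$ which all agree on some $k$ points. Then $\phi(0)=|\Omega_i|$, $\phi(m)=1$ and $\phi(k+1)\ge\phi(k)/m$. So the numbers $e_k=1-\log_m(\phi(k)/\phi(k+1))$, for $0\le k<m$, are nonnegative and have sum at most $m/2000$.

Call $k$ \emph{bad} if $\phi(k+j)>m^{-j/2}\phi(k)$ for some $j\ge1$, or equivalently if $e_k+\dots+e_{k+j-1}>j/2$. Working from left to right, we can cover the bad values by disjoint intervals of this kind. Hence there are at most $m/1000$ of them. Therefore some $k\le m/4$ is not bad for any of the $r$ sets.

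Put $w=m-k$. For each $i$, take a largest subfamily of $\Omega_i$ which agrees on $k$ points, and multiply it on both sides so that it fixes the last $k$ points. Let $\mu_i$ be the uniform measure on the resulting subset of $\Sym(w)$. A sample from $\mu_i$ takes prescribed values at $j$ prescribed points with probability at most $w^{-j/2}$. So if $x,y$ are independent samples and $f>w^{3/4}$, then
\begin{equation}\label{eq:fixed}
\PP(xy^{-1}\text{ has exactly $f$ fixed points})\le\binom wfw^{-f/2}\le(ew^{-1/4})^f.
\end{equation}

\step{2}{Fourier coefficients}

Let $\Phi$ be an irreducible unitary representation of $\Sym(w)$, with character $\chi$ and dimension $D$. We claim that if $\pi$ has $f$ fixed points, then
\begin{equation}\label{eq:ratio}
|\chi(\pi)|/D\le(w^f/D)^{1/10}.
\end{equation}
This is trivial if $w^f\ge D$. Otherwise $f<w/2$, because $D^2\le w!$. Restrict $\chi$ to the symmetric group on the points moved by $\pi$. This subgroup has index at most $w^f$, so by Frobenius reciprocity each irreducible constituent $\psi$ has $\psi(1)\ge D/w^f$. By Theorem \ref{thm:characters}(i), $|\psi(\pi)|\le\psi(1)(w^f/D)^{1/10}$. Summing over the constituents, with multiplicity, gives \eqref{eq:ratio}.

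Write $\hat\mu(\Phi)=\sum_x\mu(x)\Phi(x)$, and let $\|\cdot\|$ be the Hilbert--Schmidt norm. We use Theorem \ref{thm:characters}(i) when $xy^{-1}$ has at most $w^{3/4}$ fixed points, and \eqref{eq:fixed} and \eqref{eq:ratio} otherwise. This gives
\begin{equation}\label{eq:fourier}
\frac{\|\hat\mu_i(\Phi)\|^2}{D}=\frac{\EE\chi(xy^{-1})}{D}\le D^{-1/10}\Big(1+\sum_{f>w^{3/4}}(ew^{-1/4+1/10})^f\Big)\le2D^{-1/10}.
\end{equation}

\step{3}{Random translates}

Given $\sigma_1,\dots,\sigma_{29}\in\Sym(w)$, let $\mu$ be the law of $x_1\sigma_1x_2\cdots\sigma_{29}x_{30}$, where the $x_i$ are independent samples from the $\mu_i$. By Schur's lemma, $\EE\|M\Phi(\sigma)M'\|^2=\|M\|^2\|M'\|^2/D$ for any $D\times D$ matrices $M,M'$ and a uniformly random $\sigma$. So for independent uniform $\sigma_1,\dots,\sigma_{29}$, \eqref{eq:fourier} gives
\[ \EE\, D\|\hat\mu(\Phi)\|^2\le D^2(2D^{-1/10})^{30}=2^{30}/D. \]
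By Theorem \ref{thm:characters}(ii), we can fix the $\sigma_i$ so that the sum of $D\|\hat\mu(\Phi)\|^2$ over all $\Phi$ with $D>1$ is $o(1)$. By Plancherel's formula, $w!\,\mu=1+c\cdot\operatorname{sgn}+R$, where $c$ is real and the average of $R^2$ is $o(1)$. Take a coset of $\Alt(w)$ on which $c\cdot\operatorname{sgn}\ge0$. There $\mu(x)=0$ implies $|R(x)|\ge1$, so the support of $\mu$ contains more than half of this coset.

If two subsets of a finite group each contain more than half of its elements, then their product is the whole group. Hence a product of translates of any $60$ consecutive sets $\Omega_i$ contains $\Alt(w)$. After conjugation, it contains all even permutations which fix any given set of $\lfloor m/4\rfloor$ points pointwise.

Let $K,K'$ be disjoint sets of that size. To finish the proof, we write any $\pi\in\Alt(m)$ as a product $\pi_1\pi_2\pi_3$ of even permutations, where $\pi_1,\pi_3$ fix $K$ pointwise and $\pi_2$ fixes $K'$ pointwise. Choose a set $I$ of size $|K'|$ such that $I$ and $\pi(I)$ avoid $K$. Let $\pi_1$ fix $K$ and send $I$ onto $K'$. Let $\pi_3$ fix $K$ and send $\pi_1(i)$ to $\pi(i)$ for every $i\in I$. Both can be chosen even, and then $\pi_2=\pi_1^{-1}\pi\pi_3^{-1}$ is as required.
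\end{proof}

We return to the rich set $W$ of size $\Omega(n)$. Put $\lambda_0=(2r+2)g+1=O(\ell)$.

\begin{lem}\label{lem:link}
Let $S$ be a light state in which each vertex owns $O(1)$ elements. Let $A,B\subseteq V\setminus W$ be disjoint sets of size $m=\Omega(n/\ell)$, where $|S|+m\lambda_0\le\eps|W|/10$. Then there is a set $U\subseteq W\setminus S$ of size $m(\lambda_0-1)$ with the following property. For every bijection $\pi:A\to B$ there are disjoint paths of length $\lambda_0$, joining each $v\in A$ to $\pi(v)$, whose inner vertices partition $U$.
\end{lem}

\begin{proof}
We build blocks $0,1,\dots,r$, each with $m$ numbered inputs and $m$ numbered outputs. In total we add $m(\lambda_0-1)$ vertices to the state, so it stays light.

For block $0$, add two vertices by Lemma \ref{lem:extension}(iii), and join them by two paths of length $2g$ by Lemma \ref{lem:connect}. Declare the vertices of this cycle to be alternately inputs and outputs. Add $m-2g$ further disjoint edges by Lemma \ref{lem:extension}(iii) and (ii), each consisting of an input and an output. The two perfect matchings of this block give a set $\Omega_0$ of two permutations. They differ by a cycle on $2g$ points, so they have opposite parity.

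For block $i\ge1$, first add $2m$ vertices as inputs and outputs. For each of the $m!$ permutations, Lemma \ref{lem:connect} allows us to extend the current state by $m$ disjoint paths of length $g$ which join the inputs to the outputs according to that permutation. There are at most $2^n$ possibilities for the set of vertices used, and $2^n=e^{O(m\ell)}=m^{o(m)}$. Hence one and the same vertex set is used for a set $\Omega_i$ of $m^{(1-o(1))m}$ permutations. This vertex set is block $i$. We continue from the state belonging to any one member of $\Omega_i$.

Let $\sigma_0,\dots,\sigma_r$ be given by Lemma \ref{lem:group}. Using paths of length $g$, join $A$ to the inputs of block $0$. For $i<r$, join the outputs of block $i$ to the inputs of block $i+1$ according to $\sigma_i$. Join the outputs of block $r$ to $B$ according to $\sigma_r$. Let $U$ be the set of all added vertices. By choosing the paths inside each block, we can realize every permutation in
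\[ \Omega_0\,\sigma_0\Omega_1\sigma_1\cdots\Omega_r\sigma_r\supseteq\Omega_0\Alt(m)=\Sym(m). \]
The resulting paths have length $(r+2)g+rg+1=\lambda_0$, and they cover $U$.
\end{proof}

\section{Proof of the main theorem}

Most of the given graph will be embedded by Lemma \ref{lem:fill}, with its ears closed by Lemma \ref{lem:connect}. To use up the remaining vertices exactly, we save for the end some long paths, some leaves, or both.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F$ be an $L$-path-degenerate graph on $n$ vertices. In its construction, join every vertex added without a neighbor, except the first, to the previous such vertex. This raises the maximum degree by at most $2$. So we may assume that only the first vertex, the \emph{root}, is added without a neighbor, and we keep the name $\Delta$ for the bound on the degrees. Choose constants
\[ \delta_1\gg\delta_2\gg\gamma\gg\alpha\gg1/C, \]
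each sufficiently small in terms of $\eps$, $\Delta$ and the previous ones, with $1/\delta_1$ an integer.

\step{1}{A spanning tree}

Let $c$ be $\lfloor L/3\rfloor$ or $\lfloor2L/3\rfloor$. From every ear $x_1\dots x_L$ delete the edge $x_cx_{c+1}$. What remains is a rooted spanning tree $T$ of $F$. We call $x_c$ and $x_{c+1}$ \emph{pins}, and the vertical paths $x_{c-g+1}\dots x_c$ and $x_{c+g}\dots x_{c+1}$ \emph{closing paths}. There are at most $2n/L$ closing paths. They are disjoint, and together they have at most $80n/C$ vertices.

By a \emph{leaf} we mean a vertex of degree one in $F$ other than the root. Let $t$ be the number of leaves. A leaf is \emph{clean} if the first $g$ vertices on its route to the root in $T$ avoid all closing paths. This route is the same for both values of $c$ until it meets an ear vertex $x_i$ with $L/4\le i\le3L/4$, and then it stays in that ear for at least $g$ more steps. So the leaf is clean unless $|i-c|\le2g$, which holds for at most one value of $c$. We choose $c$ so that at least $t/2$ leaves are clean.

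Order the vertices of $T$ by depth-first search, visiting the children of each vertex in increasing order of their numbers of descendants. \emph{Intervals} refer to this order. Consider an initial interval with last vertex $v$. The upper end of an edge of $T$ leaving it is either $v$, or an ancestor of $v$ whose last child is not an ancestor of $v$. There are at most $\log_2n$ such ancestors, since the number of descendants at least halves below each of them. Consequently,
\begin{equation}\label{eq:interval}
\text{every interval is joined to its complement by $O(\log n)$ edges of $T$.}
\end{equation}

\step{2}{The parts saved for the end}

We define a constant $\delta$, an integer $s$, an interval $Y$ and a set $B\subseteq Y$ as follows.

\emph{Case 1: $t\le\alpha n/\ell$.} Put $\delta=\delta_1$, $s=0$, $Y=V(T)$ and $B=\emptyset$.

\emph{Case 2: $\alpha n/\ell<t\le10\delta_2n$.} Put $\delta=\delta_1$ and $s=\lfloor\Delta^{-50}t\rfloor$. Split $V(T)$ into $1/\delta$ intervals of nearly equal size, and let $Y$ be one with at most $\delta t$ leaves. Let $B$ consist of the vertices all of whose descendants lie in $Y$ and outside the closing paths.

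\emph{Case 3: $t>10\delta_2n$.} Put $\delta=\delta_2$ and $s=\lfloor\gamma n\rfloor$, and let $Y=B$ consist of the last $\lceil\delta n\rceil$ vertices.

In all cases $B$ is closed under taking descendants, $|B|\le\delta n+1$ and $s\le\Delta^{-50}t$. Moreover, $s/n$ is as small as we wish in terms of $\delta$.

\smallskip

\emph{Threads.} These are chosen only if $|B|<\delta n/4$, which excludes Case 3. Put
\[ m=\lfloor\gamma n/\ell\rfloor,\qquad h=\lceil\delta n/(10m)\rceil,\qquad\lambda=g+h+\lambda_0. \]
As $\gamma$ is small, $\lambda+2\le2h$. Let $Q$ be the set of vertices of $Y\setminus B$ which are leaves, are pins, or have a child outside $Y$. In Case 2 the set $Y\setminus B$ contains no leaves, so $|Q|\le2\alpha n/\ell$ in both cases, by \eqref{eq:interval}. Every other vertex of $Y\setminus B$ has a child in $Y\setminus B$. Therefore at most $|Q|$ vertices of $Y\setminus B$ have two or more children in $Y\setminus B$.

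Remove these vertices, the set $Q$ and the closing paths from $Y\setminus B$. At least $\delta n/3$ vertices remain, and they form at most $2|Q|+2n/L\le5\alpha n/\ell$ vertical paths. Since $\delta n/(6h)-5\alpha n/\ell\ge m$, these contain $m$ disjoint paths with $\lambda+2$ vertices each. We call them \emph{threads}. Their inner vertices have degree two in $F-B$. Let $\Theta$ be the set of these $m\lambda$ inner vertices. If $|B|\ge\delta n/4$, put $\Theta=\emptyset$.

\smallskip

\emph{Marked paths.} These are chosen only in Cases 2 and 3. There $t\ge n/d$ and $t=n^{1-o(1)}$, and at least $t/5$ clean leaves lie on one side of $Y$ in the order. Among them take consecutive groups of $\lceil t/2^k\rceil$ leaves, for $k=10,\dots,k_*$, and let $I_k$ be the interval spanned by group $k$. By \eqref{eq:interval}, all but $O(\Delta^{2k+4}\log n)=n^{o(1)}$ leaves of group $k$ are the lower end of a vertical path with $2k+4$ vertices inside $I_k$. These paths avoid $Y$, and they avoid the closing paths because the leaves are clean. Each meets at most $(2k+4)\Delta^{2k+4}$ of them, so we can find at least $t\Delta^{-4k}$ disjoint ones.

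We have $t\Delta^{-40}\ge2s$, and $t\Delta^{-4k}\ge\lceil2n/a^{k-1}\rceil$ for $10<k\le k_*$. So we can \emph{mark} $2s$ disjoint such paths in $I_{10}$, and $\lceil2n/a^{k-1}\rceil$ in $I_k$ for each $k>10$. The marked paths have at most $50s$ vertices in total, and $s\ge n/a^{10}$.

\step{3}{Partitioning $V$}

Put $\rho=\lfloor\eps\delta n/100\rfloor$. By Proposition \ref{prop:partition}, we partition $V$ into the following rich sets.
\begin{itemize}
\item A set $W_0$ of size $n-|B|-|\Theta|-2s$, and sets $W',W''$ of size $\rho$.
\item If there are threads: sets $A_0,A_{h+1}$ of size $m$, and sets $A_1,\dots,A_h$ of nearly equal size with total size $|\Theta|-2\rho-2m$. This total lies between $hm-2\rho$ and $hm$, so $(1-\eps)m\le|A_i|\le m$.
\item In Cases 2 and 3, with $\tau=\lfloor\eps s/3\rfloor$: sets $P$, $W^*$, $Z$ of sizes $s$, $\tau$, $s-3\tau$, and sets $W_1,\dots,W_{j+1}$ described next.
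\end{itemize}
Let $j$ be maximal with $(2^j-1)\tau\le|B|+\tau$. Put $N_{j+1}=\tau$ and $N_i=2^{j-i}\tau$ for $2\le i\le j$, and define $N_1$ by $N_1+\dots+N_j=|B|+\tau$. Then $N_1\ge|B|/2$ and $N_i/6\le N_{i+1}\le N_i$. We take $|W_i|=N_i$, except that $|W_1|=N_1-2\rho$ if there are no threads; in that case $N_1\ge\delta n/8$.

The sizes add up to $n$, and each is at least $N_0$ because $C$ is large.

\step{4}{Embedding most of $F$}

We keep a light state in $W'$, and in Case 3 also one in $W^*$, which then has size $\Omega(n)$. The closing paths are embedded in $W'$ in Cases 1 and 2, and in $W^*$ in Case 3. To begin with, we use Lemma \ref{lem:extension}(iii) and (ii) to add to the appropriate state one new edge for each ear, and we map the two pins of the ear to its ends.

Now play the game of Lemma \ref{lem:fill} with $X=X^+=W_0$, $W=W''$, $\xi=\eps\delta/200$ and $J=T-B-\Theta$, presenting the vertices in our order. The roots of $J$ are the root of $T$ and the lower ends of the threads, and they get arbitrary distinct anchors. We act as the opponent in two situations.
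\begin{enumerate}[(a)]
\item When the parent of the top of a closing path has received its image, we join that image to the image of the pin by an addable path of length $g$ (Lemma \ref{lem:connect}), and map the closing path along it. Its vertices are taken when their turn comes.
\item When the top of a marked path in $I_k$ has received its image, we submit that image as a request of batch $k$, for the set $P$ and the state in $W'$. If the request succeeds, we map the next $2k+2$ vertices of the marked path along the added path. The parent of its leaf is thus mapped into $P$. These vertices and the leaf are taken when their turn comes, and the leaf is \emph{postponed}, that is, it gets no image for now. If the request fails, we take nothing.
\end{enumerate}
At most $80n/C+50s$ vertices are taken or added to these states. The forest $J$ has $|W_0|+2s$ vertices and at most $\gamma n+1$ roots. By the choice of constants, the states stay light and Lemma \ref{lem:fill} applies. The batches arrive in order, so by Lemma \ref{lem:cover} all of $P$ is reached. Hence exactly $s$ leaves are postponed, and their parents are mapped bijectively onto $P$.

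We have now embedded $F-B-\Theta$, except for the postponed leaves. Let $R$ be the set of unused vertices of $W_0\cup W'\cup W''$. In Cases 1 and 2 we have $|R|=2\rho$. In Case 3 the size of $R$ exceeds $2\rho$ by the number of vertices of $J$ mapped into $W^*$, which is at most $80n/C$.

\step{5}{Embedding the threads}

Suppose that there are threads. Let $u_i$ and $v_i$ be the images of the upper and lower ends of the $i$-th thread; they lie outside $W'$. By Lemma \ref{lem:connect}, join $u_1,\dots,u_m$ to the $m$ vertices of $A_0$ by disjoint paths of length $g$ through $W'$. Then apply Lemma \ref{lem:link} in $W'$ to the sets $A_{h+1}$ and $\{v_1,\dots,v_m\}$, obtaining a set $U$. Both steps are possible since $m(g+\lambda_0)=O(\gamma n)$.

Exactly $2\rho-m(g+\lambda_0-2)$ vertices of $R$ lie outside these paths and outside $U$. This number equals $hm-\sum_{i=1}^h|A_i|$. So we can distribute these vertices among $A_1,\dots,A_h$ to give every set size $m$. Every vertex of $V$ has at least $(1/2+2\eps)(1-\eps)pm\ge(1/2+\eps)pm$ neighbors in each $A_i$. By Proposition \ref{prop:expansion}(ii), there is a perfect matching between $A_i$ and $A_{i+1}$ for each $0\le i\le h$.

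These matchings extend the path starting at $u_i$ to a vertex $u_i'\in A_{h+1}$. By the property of $U$, we can join each $u_i'$ to $v_i$, covering $U$. The resulting paths from $u_i$ to $v_i$ have length $g+(h+1)+\lambda_0=\lambda+1$, and we map the threads onto them. They use all of $R$ and all of the sets $A_i$. In Case 1 this completes the embedding of $F$.

\step{6}{Embedding $B$ and the postponed leaves}

We embed $B$ in rounds $i=1,2,\dots$, until it is exhausted. Let $X_i$ be the set of vertices of $R\cup W_1\cup\dots\cup W_i$ which are unused at the start of round $i$. We maintain that $W_{i+1},\dots,W_{j+1}$ are then untouched, and that
\begin{equation}\label{eq:rounds}
N_i\le|X_i|\le7N_i/6\qquad\text{and}\qquad|X_i\setminus W_i|\le\eps N_i/2.
\end{equation}
This holds for $i=1$. Indeed, $X_1=W_1$ if there are threads. Otherwise $X_1=W_1\cup R$, where $2\rho\le|R|\le3\rho\le\eps N_1/2$.

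In round $i$, let $J$ be the subforest of $T$ induced by the next $|X_i|$ vertices of $B$, or by all remaining ones if there are fewer. The anchor of a root of $J$ is the image of its parent in $T$. Apply Lemma \ref{lem:fill} with $X=X_i$, $X^+=W_i$, $W=W_{i+1}$ and $\xi=1/7$. Here $\theta$ depends only on $\eps$ and $\Delta$. We check the bounds on the numbers of roots and of taken vertices.

In Case 2 nothing is taken. No root of $J$ is a descendant of another, and each has a leaf of $Y$ among its descendants. So there are at most $\delta_1t\le\theta\tau$ roots, by the choice of $\delta_1$. In Case 3 there are $O(\log n)$ roots, by \eqref{eq:interval}. We continue to embed closing paths in $W^*$ as in (a), which takes at most $80n/C\le\min\{\theta,\eps/4\}\tau$ vertices.

Suppose that $B$ is not exhausted in round $i$. Then $i<j$, since $N_1+\dots+N_j\ge|B|$. If $x$ vertices were taken and $y$ were mapped into $W_{i+1}$, then $x+y$ vertices of $X_i$ remain unused. Hence $|X_{i+1}|=N_{i+1}+x$ and $|X_{i+1}\setminus W_{i+1}|=x+y$. As $x,y\le\eps N_{i+1}/4$, this gives \eqref{eq:rounds} for the next round.

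Once $B$ is embedded, only the $s$ postponed leaves remain. The set $Z^+$ of unused vertices has size $s$ and contains the rich set $Z$, where $|Z|\ge(1-\eps)s$. The set $P$ is also rich. By Proposition \ref{prop:expansion}(ii), there is a perfect matching between $P$ and $Z^+$. Map each postponed leaf to the partner of the image of its parent.

Every edge of $T$ is now mapped to an edge of $H$, and so is every edge joining the two pins of an ear. Thus $H$ contains $F$.
\end{proof}

\section{Concluding remarks}

We have shown that the minimum degree condition which makes a subgraph of $G(n,p)$ Hamiltonian also forces all spanning path-degenerate graphs of bounded degree, with ears as short as possible up to a constant factor. The proof does not use the theorem of Lee and Sudakov or the rotation-extension technique, and it uses randomness of the host graph only through Proposition \ref{prop:edges}.

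Our constant $C$ is very large, and it depends on $\Delta$. We do not know the best constant in the bound on $L$. We also do not know whether the theorem extends down to the threshold for Hamiltonicity, when every vertex is required to keep a $(1/2+\eps)$ fraction of its own edges. Our argument needs sets of size $o(n/\ell)$ to be rich, or at least sets whose size is a small constant times $n/\ell$, and near that threshold such sets do not even dominate the graph.

Finally, Lemma \ref{lem:link} is purely existential. It would be interesting to find a polynomial time algorithm which constructs a linking system of depth $O(\log n/\log(np))$ in $H$ and routes a given permutation through it.

\begin{thebibliography}{99}
\small
\setlength{\itemsep}{0pt}

\bibitem{ABET} P.~Allen, J.~B\"ottcher, J.~Ehrenm\"uller and A.~Taraz, The bandwidth theorem in sparse graphs, arXiv:1612.00661.

\bibitem{ABKN} P.~Allen, J.~B\"ottcher, Y.~Kohayakawa and M.~Neve, Local resilience for containment of bounded degree spanning subgraphs, arXiv:2609.14834.

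\bibitem{AlSp} N.~Alon and J.~Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{BCS} J.~Balogh, B.~Csaba and W.~Samotij, Local resilience of almost spanning trees in random graphs, \emph{Random Structures Algorithms} 38 (2011), 121--139.

\bibitem{CLZ} A.~Cohen Antonir, L.~Lichev and M.~Zhukovskii, Universality in random graphs via optimal linking systems: trees and beyond, arXiv:2608.06358.

\bibitem{Dirac} G.~A.~Dirac, Some theorems on abstract graphs, \emph{Proc. London Math. Soc.} 2 (1952), 69--81.

\bibitem{DKLMPS} N.~Dragani\'c, J.~Kim, H.~Lee, D.~Munh\'a Correia, M.~Pavez-Sign\'e and B.~Sudakov, Hamilton cycles in pseudorandom graphs: resilience and approximate decompositions, arXiv:2507.22807.

\bibitem{FrPi} J.~Friedman and N.~Pippenger, Expanding graphs contain all small trees, \emph{Combinatorica} 7 (1987), 71--76.

\bibitem{GLPS} N.~Gill, N.~Lifshitz, L.~Pyber and E.~Szab\'o, Initiating the proof of the Liebeck--Nikolov--Shalev conjecture, preprint, 2024.

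\bibitem{Hax} P.~Haxell, Tree embeddings, \emph{J. Graph Theory} 36 (2001), 121--130.

\bibitem{HMMP} J.~Hyde, N.~Morrison, A.~M\"uyesser and M.~Pavez-Sign\'e, Spanning trees in pseudorandom graphs via sorting networks, preprint, 2023.

\bibitem{JLR} S.~Janson, T.~{\L}uczak and A.~Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.

\bibitem{Koh} Y.~Kohayakawa, Szemer\'edi's regularity lemma for sparse graphs, in \emph{Foundations of Computational Mathematics}, Springer, 1997, 216--230.

\bibitem{KSS} J.~Koml\'os, G.~N.~S\'ark\"ozy and E.~Szemer\'edi, Proof of a packing conjecture of Bollob\'as, \emph{Combin. Probab. Comput.} 4 (1995), 241--255.

\bibitem{LaSh} M.~Larsen and A.~Shalev, Characters of symmetric groups: sharp bounds and applications, \emph{Invent. Math.} 174 (2008), 645--687.

\bibitem{LeSu} C.~Lee and B.~Sudakov, Dirac's theorem for random graphs, \emph{Random Structures Algorithms} 41 (2012), 293--305.

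\bibitem{LiSh} M.~W.~Liebeck and A.~Shalev, Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks, \emph{J. Algebra} 276 (2004), 552--601.

\bibitem{Lif} N.~Lifshitz, Completing the proof of the Liebeck--Nikolov--Shalev conjecture, preprint, 2024.

\bibitem{LiOs} Y.~Lin and P.~Ossona de Mendez, Path degeneracy and applications, arXiv:2503.18614.

\bibitem{MoBorn} R.~Montgomery, Hamiltonicity in random graphs is born resilient, \emph{J. Combin. Theory Ser. B} 139 (2019), 316--341.

\bibitem{MoTrees} R.~Montgomery, Spanning trees in random graphs, \emph{Adv. Math.} 356 (2019), 106793.

\bibitem{NST} R.~Nenadov, A.~Steger and M.~Truji\'c, Resilience of perfect matchings and Hamiltonicity in random graph processes, \emph{Random Structures Algorithms} 54 (2019), 797--819.

\bibitem{SuVu} B.~Sudakov and V.~H.~Vu, Local resilience of graphs, \emph{Random Structures Algorithms} 33 (2008), 409--433.

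\end{thebibliography}

\end{document}
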